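\documentclass[abstract=true, DIV=16, parskip=half]{scrartcl}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{microtype}
\usepackage[colorlinks]{hyperref}

\newcommand{\fO}{\mathcal{O}}
\newcommand{\N}{\mathbb{N}_0}
\newtheorem{theorem}{Theorem}

\title{Shellsort networks: Pratt's bound is tight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\vspace{-0.6in}
\begin{abstract}
A \emph{Shellsort network} performs the passes of Shellsort with comparisons that are fixed in advance. In 1972, Pratt gave such a network with $\fO(n\log^2 n)$ comparators. Cypher proved in 1989 that $\Omega(n\log^2 n/\log\log n)$ are needed if the increments decrease, and Plaxton, Poonen, and Suel proved in 1992 that $\Omega(n(\log n/\log\log n)^2)$ are needed for arbitrary increments.

For ordinary Shellsort, the standard way to bound the running time is to add up the worst cases of the individual passes. The smallest possible value of this \emph{pass-wise cost} was likewise only known to lie between $\Omega(n(\log n/\log\log n)^2)$ and $\fO(n\log^2 n)$.

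We prove a lower bound of $\Omega(n\log^2 n)$ on both quantities, for every increment sequence, so Pratt's construction is optimal in both senses. We also show that networks with decreasing increments need depth $\Omega(\log^2 n)$ even if their passes are left unfinished. The proofs adapt the multi-scale entropy potential that Kozma recently used for sorting by block-reversals.
\end{abstract}

\section{Introduction}

\emph{Shellsort}~\cite{Shell} sorts an array $(a_0,\dots,a_{n-1})$ of distinct keys in passes, governed by \emph{increments} $h_1,\dots,h_m\in\{1,\dots,n-1\}$. An \emph{$h$-chain} is a residue class of positions modulo $h$, and the array is \emph{$h$-sorted} if $a_x<a_{x+h}$ for all $0\le x<n-h$. Pass $t$ makes the array $h_t$-sorted by running insertion sort on each $h_t$-chain. The increments may depend on $n$ and may come in any order. One of them must be $1$, as otherwise the array $(2,1,3,4,\dots,n)$ is never changed.

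In a \emph{Shellsort network}, pass $t$ is a fixed list of comparators. Each of them joins two positions at distance $h_t$ and exchanges their keys if these are out of order. The only requirement is that, for every input, the array is $h_t$-sorted at the end of pass $t$. Let $N(n)$ be the least number of comparators in such a network, over all increment sequences.

Pratt~\cite{Pratt} showed that $N(n)\in\fO(n\log^2 n)$. Cypher~\cite{Cypher} proved a lower bound of $\Omega(n\log^2 n/\log\log n)$ for networks with decreasing increments. For arbitrary increments, Plaxton, Poonen, and Suel~\cite{PPS,Poonen,PS} proved $N(n)\in\Omega(n(\log n/\log\log n)^2)$. Whether some Shellsort network has $o(n\log^2 n)$ comparators has remained open since, even for decreasing increments; see~\cite{Sedgewick} for a survey.

A related question concerns the ordinary, adaptive algorithm. Define the \emph{pass-wise cost} of an increment sequence as the sum, over all $t$, of the worst-case number of comparisons in pass $t$. Let $P(n)$ be its minimum over all sequences. This is the quantity that the classical worst-case analyses bound~\cite{Pratt,IS}. The results above place it between $\Omega(n(\log n/\log\log n)^2)$ and $\fO(n\log^2 n)$.

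Recent work gives worst-case bounds for special families of increments~\cite{Zang,ZN}, and Du and Wan~\cite{DW} showed that $\fO(n\log n)$ comparisons can be achieved on average. To our knowledge, the general worst-case bounds have not changed since 1992.

\paragraph{The complexity of Shellsort networks.}
We recall the upper bound~\cite{Pratt}. Take as increments all numbers $2^i3^j<n$, in decreasing order. A $g$-sorted array stays $g$-sorted in later passes, so when increment $h$ is reached, the array is $2h$-sorted and $3h$-sorted. Only neighbors in an $h$-chain can then be out of order, and two layers of comparators finish the pass. There are $\fO(\log^2 n)$ passes, so both $N(n)$ and $P(n)$ are in $\fO(n\log^2 n)$.

Our main result is that no choice of increments does better.

\begin{theorem}\label{thm1}
$N(n)\in\Omega(n\log^2 n)$ and $P(n)\in\Omega(n\log^2 n)$.
\end{theorem}

In particular, every Shellsort network has depth $\Omega(\log^2 n)$. For decreasing increments, the depth bound holds even if the passes do not finish their work, as in brick sort~\cite{Sedgewick}.

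\begin{theorem}\label{thm2}
Suppose that a sorting network on $n$ inputs has $D$ layers, where layer $t$ consists of disjoint comparators joining positions at distance $g_t$, and $g_1\ge g_2\ge\dots\ge g_D$. Then $D\in\Omega(\log^2 n)$.
\end{theorem}

The strategy comes from Kozma's lower bound for sorting by block-reversals~\cite{Kozma}. One adds up entropies of windows whose sizes are powers of two. Each of the $\Theta(\log n)$ scales has to change by $\Theta(\log n)$ on average, while the effect of one operation decays geometrically away from the operation's own scale.

Kozma measures the entropy of the array being sorted. A network has to be prepared for many arrays at once, so we measure instead the entropy of the set of distances at which the array is guaranteed to be sorted. This set, and the use of inputs that are already sorted for the earlier increments, are familiar from the previous lower bounds~\cite{WS,Cypher,Poonen,PS}. The new step is to bound the change in entropy at all scales by the cost of a single pass.

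Throughout, $n$ is sufficiently large, $\log=\log_2$, and $\N=\{0,1,2,\dots\}$.

\paragraph{The cost of a pass.}
Fix the increments $h_1,\dots,h_m$, and let
$$\Sigma_t=\{c_1h_1+\dots+c_th_t : c_1,\dots,c_t\in\N\}.$$
Thus $\Sigma_0=\{0\}$ and $\Sigma_m=\N$. Call pass $t$ \emph{fresh} if $h_t\notin\Sigma_{t-1}$. If it is not fresh, then $\Sigma_t=\Sigma_{t-1}$.

Call an array \emph{$t$-ready} if it is $h_s$-sorted for all $s<t$. In both models, a $t$-ready input reaches pass $t$ unchanged. An \emph{$h$-inversion} is a pair of positions $x<y$ in the same $h$-chain with $a_x>a_y$. Let $X_t$ be the largest number of $h_t$-inversions in a $t$-ready array.

By the \emph{cost} of a pass we mean its number of comparators in the network model, and its worst-case number of comparisons in the adaptive model. We claim that in both models
\begin{equation}\label{eq:cost}
\text{a fresh pass $t$ costs at least }\max\{X_t,\ n-h_t\}.
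\end{equation}
An exchange of two neighbors in a chain removes exactly one $h_t$-inversion, which gives the bound $X_t$. Insertion sort makes a comparison for every key that is not first in its chain, so it makes at least $n-h_t$ comparisons.

It remains to see that a network needs $n-h_t$ comparators. Let $d\notin\Sigma_{t-1}$ be a positive integer and let $0\le x<n-d$. Put the largest keys on the positions in $x+\Sigma_{t-1}$ and the other keys elsewhere, each group in increasing order. This array is $t$-ready, and $a_x>a_{x+d}$. Now take $d=h_t$. If pass $t$ had no comparator joining $x$ and $x+h_t$, these two keys could never pass each other. So each of these $n-h_t$ comparators is present.

\paragraph{Potential.}
For a scale $\lambda\ge1$ and a set $A\subseteq\N$, define the \emph{weight}
$$\mu_\lambda(A)=\sum_{x\in A}e^{-x/\lambda}.$$
It counts the elements of $A$ in a soft window of width $\lambda$. If $0\in A$, the \emph{entropy} of $A$ at scale $\lambda$ is
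$$E_\lambda(A)=\ln\mu_\lambda(A).$$
This is the min-entropy of the distribution on $A$ whose probabilities are proportional to $e^{-x/\lambda}$.

Let $k=\lfloor\log n-2\log\log n\rfloor$, so that $2^k\le n/\log^2 n$. The potential after $t$ passes is
$$\Phi_t=\sum_{j=1}^k E_{2^j}(\Sigma_t).$$
We will use the elementary bounds $1/z\le 1/(1-e^{-z})\le 1+1/z$ for $z>0$. They give $\mu_\lambda(\N)\ge\lambda$, and hence
\begin{equation}\label{eq:total}
\Phi_0=0,\qquad \Phi_m\ge\frac{k(k+1)}{2}\ln 2\in\Omega(\log^2 n).
\end{equation}

We will show that pass $t$ raises the potential by $\fO(\log^2(2+X_t/n))$. In the next two paragraphs we fix a pass $t$ and a scale $\lambda\le 2^k$, and abbreviate
$$h=h_t,\qquad \Sigma=\Sigma_{t-1},\qquad \Sigma'=\Sigma_t,\qquad \mu=\mu_\lambda,\qquad \omega=1+4X_t/n.$$

\paragraph{Hard inputs for a single pass.}
Call a nonempty set $U\subseteq\N$ \emph{closed} if $U+\Sigma\subseteq U$, and let
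$$I(U)=\sum_{c\ge1}\mu\bigl((U+ch)\setminus U\bigr).$$
Equivalently, $I(U)$ is the sum of $e^{-b/\lambda}$ over all pairs $u<b$ with $u\in U$, $b\notin U$, and $u\equiv b\pmod h$. We claim that
\begin{equation}\label{eq:iso}
I(U)\le\omega\,\mu(U)\qquad\text{for every closed }U.
\end{equation}

To prove this, we turn $U$ into a random $t$-ready array by a race of exponential clocks. Such races are a standard device, used for instance in low-diameter graph decompositions~\cite{MPX}.

For each integer $y<n$, negative integers included, let $T_y$ be an independent exponential random variable with rate $e^{y/\lambda}$. The rates have a finite sum. So in any nonempty set of clocks, almost surely a unique clock has the smallest value, and each clock wins with probability proportional to its rate. For each position $x$, let
$$A_x=\{x-u:u\in U\},\qquad \tau_x=\min_{y\in A_x}T_y.$$
Assign the keys $1,\dots,n$ to the positions in order of decreasing $\tau_x$, breaking ties from left to right. Thus, for $x<x'$, we have $a_x>a_{x'}$ exactly when $\tau_x<\tau_{x'}$.

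Let $s<t$ and $x+h_s<n$. Since $U$ is closed, $A_x\subseteq A_{x+h_s}$, and so $\tau_x\ge\tau_{x+h_s}$. The array is therefore always $t$-ready.

Next, consider positions $x<x+d<n$. We have $a_x>a_{x+d}$ exactly when the winner of $A_x\cup A_{x+d}$ lies outside $A_{x+d}$. Write $y=x+d-v$. Then $y\in A_{x+d}$ means $v\in U$, and $y\in A_x$ means $v\in U+d$. The rate of $T_y$ is proportional to $e^{-v/\lambda}$. Since $\mu(U+d)\le\mu(U)$, we obtain
$$\Pr[a_x>a_{x+d}]=\frac{\mu((U+d)\setminus U)}{\mu((U+d)\cup U)}\ge\frac{\mu((U+d)\setminus U)}{2\mu(U)}.$$

For each $d=ch\le n/2$ there are at least $n/2$ choices of $x$. The expected number of $h$-inversions is at most $X_t$, so
$$\sum_{c\ge1,\ ch\le n/2}\mu\bigl((U+ch)\setminus U\bigr)\le\frac{4X_t}{n}\,\mu(U).$$
As $\mu(U+d)=e^{-d/\lambda}\mu(U)$, the remaining terms of $I(U)$ add up to at most
$$\mu(U)\sum_{d>n/2}e^{-d/\lambda}\le\mu(U)\,(1+\lambda)\,e^{-(\log^2 n)/2}\le\mu(U).$$
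This proves~\eqref{eq:iso}.

\paragraph{The change in entropy at one scale.}
Let $\Delta_\lambda=E_\lambda(\Sigma')-E_\lambda(\Sigma)$, and put $\rho=\lambda/h$ and $q=e^{-1/\rho}$.

Let $Y$ consist of the least element of $\Sigma$ in each residue class modulo $h$ that meets $\Sigma$. Then $\Sigma'$ is the disjoint union of the \emph{rays} $\{y,y+h,y+2h,\dots\}$ with $y\in Y$, and so $\mu(Y)=(1-q)\,\mu(\Sigma')$. Since $Y\subseteq\Sigma$, we get a first bound:
\begin{equation}\label{eq:small}
\Delta_\lambda\le-\ln(1-q)\le\ln(1+\rho).
\end{equation}

This suffices when $\lambda$ is not much larger than $h$. At larger scales we show that a cheap pass can add only a small fraction of the weight of the rays. Let $r\ge1$ be an integer, and let
$$U=\Sigma+\{0,h,\dots,(r-1)h\}.$$
Both $\Sigma$ and $U$ are closed, and $\Sigma\subseteq U\subseteq\Sigma'$. Every $b\in\Sigma'\setminus\Sigma$ falls under at least one of three cases.
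\begin{enumerate}[(i)]
\item $b\notin U$. The first $r$ points of the ray of $b$ lie in $U$, so they all precede $b$. Hence $b$ contributes at least $re^{-b/\lambda}$ to $I(U)$.
\item At least $r$ elements of $\Sigma$ precede $b$ on its ray. Then $b$ contributes at least $re^{-b/\lambda}$ to $I(\Sigma)$.
\item $b\in U$, and fewer than $r$ elements of $\Sigma$ precede $b$ on its ray. Then $b=u+ih$, where $1\le i<r$ and $u$ is one of the first $r-1$ elements of $\Sigma$ on the ray. A ray has at most $r^2$ such points, and none weighs more than the first point of the ray.
\end{enumerate}
Adding up the three cases, and using~\eqref{eq:iso} and $1-q\le1/\rho$, we find
$$\mu(\Sigma')-\mu(\Sigma)\le\frac{I(U)+I(\Sigma)}{r}+r^2\mu(Y)\le\Bigl(\frac{2\omega}{r}+\frac{r^2}{\rho}\Bigr)\mu(\Sigma').$$

Let $\rho_0=(12\omega)^3$ and suppose that $\rho\ge\rho_0$. Choose $r=\lceil\rho^{1/3}\rceil\le2\rho^{1/3}$. The factor in parentheses is then at most $6\omega\rho^{-1/3}\le1/2$. Since $-\ln(1-z)\le2z$ for $0\le z\le1/2$, it follows that
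\begin{equation}\label{eq:large}
\Delta_\lambda\le(\rho_0/\rho)^{1/3}\qquad\text{whenever }\rho\ge\rho_0.
\end{equation}

\paragraph{Adding up the scales.}
As $\lambda$ runs through $2,4,\dots,2^k$, the ratio $\rho$ doubles at each step, while $\rho_0$ stays fixed. We split the scales into three ranges.
\begin{itemize}
\item If $\rho<1$, then $\Delta_\lambda\le\rho$ by~\eqref{eq:small}. These terms sum to at most $2$.
\item At most $1+\log\rho_0$ scales have $1\le\rho<\rho_0$. By~\eqref{eq:small}, each contributes at most $\ln(1+\rho_0)$.
\item By~\eqref{eq:large}, the terms with $\rho\ge\rho_0$ sum to at most $1/(1-2^{-1/3})<5$.
\end{itemize}
Hence, for an absolute constant $C$,
$$\Phi_t-\Phi_{t-1}\le7+(1+\log\rho_0)\ln(1+\rho_0)\le C\log^2(2+X_t/n).$$

Very large increments can be ignored. If $h_t\ge n/3$, then $q\le e^{-(\log^2 n)/3}$ at all our scales, and $\Delta_\lambda\le2q$ by~\eqref{eq:small}. Only fresh passes change the potential, and there are fewer than $n$ of them because their increments are distinct. So the passes with $h_t\ge n/3$ together raise the potential by at most $2nk\,e^{-(\log^2 n)/3}\le1$.

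Let $F$ be the set of fresh passes with $h_t<n/3$. By~\eqref{eq:total},
\begin{equation}\label{eq:main}
\sum_{t\in F}\log^2\Bigl(2+\frac{X_t}{n}\Bigr)\ge\frac{\Phi_m-1}{C}\in\Omega(\log^2 n).
\end{equation}
By~\eqref{eq:cost}, and since $\log^2 z\le2z$ for $z\ge2$, a pass $t\in F$ costs at least
$$\max\{X_t,\ n/2\}\ge\frac{2n+X_t}{5}\ge\frac{n}{10}\log^2\Bigl(2+\frac{X_t}{n}\Bigr).$$
Summing over $F$ gives a total cost of $\Omega(n\log^2 n)$ in both models. This proves Theorem~\ref{thm1}.

\paragraph{Unfinished passes.}
We turn to Theorem~\ref{thm2}. Fix a scale $\lambda=2^j$ with $1\le j\le k$. Now let $\Sigma$ be the set of nonnegative integer combinations of those $g_t$ that are at least $\lambda$, and let $\ell$ be the sum of $g_t$ over the layers with $g_t<\lambda$. We claim that
\begin{equation}\label{eq:layers}
\ln\lambda-1\le E_\lambda(\Sigma)+\ell/\lambda.
\end{equation}
If $\ell+\lambda>n$, then $\ell/\lambda>\log^2 n-1$ and the claim is clear. So assume $\ell+\lambda\le n$.

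A sorting network also sorts inputs with repeated keys. Give it the array with ones at the positions in $\Sigma$ and zeros elsewhere. The layers with $g_t\ge\lambda$ come first and change nothing. In the remaining layers, the one that starts at position $0$ moves a distance of at most $\ell$. The output is sorted, so it has ones at all of the positions $\ell,\dots,\ell+\lambda-1$. Comparators move ones only to the right, so the total weight of their positions never increases. Thus $\mu_\lambda(\Sigma)\ge\lambda e^{-1-\ell/\lambda}$, which is~\eqref{eq:layers}.

The bound~\eqref{eq:small} used nothing about the cost of a pass. Applying it to the generators of $\Sigma$ one at a time gives $E_\lambda(\Sigma)\le\sum_{t:\,g_t\ge\lambda}\lambda/g_t$. So~\eqref{eq:layers} becomes
$$j\ln2-1\le\sum_{t=1}^D\min\Bigl\{\frac{2^j}{g_t},\frac{g_t}{2^j}\Bigr\}.$$
Sum this over $j=1,\dots,k$. Each layer contributes at most $4$ to the right-hand side, while the left-hand side adds up to $\Omega(\log^2 n)$. This proves Theorem~\ref{thm2}.

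\paragraph{Remarks.}
On passes like Pratt's, the potential even gives the right leading constant. Suppose that in every pass only neighbors in a chain can be out of order. For $h=h_t<n/3$, the arrays used to prove~\eqref{eq:cost} then show that $2h,3h\in\Sigma_{t-1}$. So $\Sigma_{t-1}$ misses at most the second point of each ray, and
$$\Delta_\lambda\le-\ln(1-q+q^2)=\ln\frac{1+q}{1+q^3}.$$
Let $Q=e^{-h/2^k}$. Over our scales, $q$ takes the values $Q,Q^2,Q^4,\dots$, and $\prod_{i\ge0}(1+z^{2^i})=1/(1-z)$ for $0<z<1$. The pass thus raises the potential by at most $\ln\frac{1-Q^3}{1-Q}\le\ln3$. By~\eqref{eq:total}, such a sequence has at least $(1-o(1))\log^2 n/(2\log3)$ passes, which is asymptotically the number that Pratt uses. We do not know the best constant for general Shellsort networks.

Theorem~\ref{thm1} does not determine the worst-case running time of adaptive Shellsort on a \emph{single} input, because our hard inputs differ from pass to pass. For that quantity,~\eqref{eq:main} only recovers the bound $\Omega(n(\log n/\log\log n)^2)$ of~\cite{PPS}. It does show what an improvement on Pratt's running time would require: some passes must take superlinear time in the worst case, and their cost must be amortized against the other passes.

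\small
\begin{thebibliography}{MPX13}

\bibitem[Cyp93]{Cypher}
R.~Cypher. A lower bound on the size of Shellsort sorting networks. \emph{SIAM J. Comput.}, 22(1):62--71, 1993. Preliminary version 1989.

\bibitem[DW26]{DW}
C.~Du and Z.~Wan. Shellsort with $O(n\log n)$ average-case complexity. arXiv:2611.27671, 2026.

\bibitem[IS85]{IS}
J.~Incerpi and R.~Sedgewick. Improved upper bounds on Shellsort. \emph{J. Comput. Syst. Sci.}, 31(2):210--224, 1985.

\bibitem[Koz26]{Kozma}
L.~Kozma. Sorting by block-reversals: closing the gap. arXiv:2611.25842, 2026.

\bibitem[MPX13]{MPX}
G.~L. Miller, R.~Peng, and S.~C. Xu. Parallel graph decompositions using random shifts. In \emph{SPAA}, 2013.

\bibitem[Poo93]{Poonen}
B.~Poonen. The worst case in Shellsort and related algorithms. \emph{J. Algorithms}, 15(1):101--124, 1993.

\bibitem[PPS92]{PPS}
C.~G. Plaxton, B.~Poonen, and T.~Suel. Improved lower bounds for Shellsort. In \emph{FOCS}, pages 226--235, 1992.

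\bibitem[Pra72]{Pratt}
V.~R. Pratt. \emph{Shellsort and Sorting Networks}. PhD thesis, Stanford University, 1972.

\bibitem[PS97]{PS}
C.~G. Plaxton and T.~Suel. Lower bounds for Shellsort. \emph{J. Algorithms}, 23(2):221--240, 1997.

\bibitem[Sed96]{Sedgewick}
R.~Sedgewick. Analysis of Shellsort and related algorithms. In \emph{ESA}, 1996.

\bibitem[She59]{Shell}
D.~L. Shell. A high-speed sorting procedure. \emph{Commun. ACM}, 2(7):30--32, 1959.

\bibitem[WS90]{WS}
M.~A. Weiss and R.~Sedgewick. Tight lower bounds for Shellsort. \emph{J. Algorithms}, 11(2):242--251, 1990.

\bibitem[Zan26]{Zang}
Z.~Zang. Improved lower bounds of the time complexity of Shellsort. arXiv:2607.08997, 2026.

\bibitem[ZN26]{ZN}
Z.~Zhao and Q.~Ni. When more generators hurt: Shellsort on full product grids. arXiv:2608.10696, 2026.

\end{thebibliography}

\end{document}
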